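\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title[Kontsevich's integrability conjectures]{Noncommutative Catalan series and Kontsevich's integrability conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a $4\times4$ matrix with noncommuting entries, invert each entry, transpose, and invert the whole matrix. Kontsevich predicted that this map is an integrable system. We prove the prediction for $n\times n$ matrix entries, for every $n$. The phase space is birational to a family of Jacobians of dimension $(2n-1)^2$, the square of the map is a translation, and a very general orbit is dense in two fibers. The map belongs to a family indexed by pairs of trees, which is periodic for Dynkin diagrams. We also prove Kontsevich's prediction that the symmetries generalizing the noncommutative Catalan series are algebraic.
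\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two-variable noncommutative Catalan numbers of Berenstein and Retakh \cite{BR} add up to the series $\mathbf C\in\CC\langle\langle X,Y\rangle\rangle$ determined by $\mathbf C=1+\mathbf CX\mathbf CY$. In Kontsevich's note \cite{Ko} this series gives a symmetry of an integrable system: for $R=\mathbf C^{-1}-YX$, the substitution $X\mapsto RXR^{-1}$, $Y\mapsto Y$ preserves the conjugacy class of every $X+tY$. Integrability has a concrete meaning there. When the variables are matrices, the phase space is fibered by torsors over abelian varieties, and symmetries translate the fibers.

Let $\Phi$ be the map that inverts each entry of an $r\times r$ matrix with noncommuting entries, transposes the result, and then inverts it as a whole. We consider $\Phi$ modulo multiplication by diagonal matrices on both sides. Alongside the noncommutative Laurent phenomenon, which motivates \cite{BR}, the note contains three predictions.

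$\bullet$ For $r=3$, the map $\Phi^3$ is the identity.

$\bullet$ For $r=4$, the map $\Phi$ is a nontrivial integrable system. As evidence, Kontsevich observes that for scalar entries the closure of a generic orbit is a union of two elliptic curves.

$\bullet$ The Catalan substitution is the member $f=1-xy$ of a family of symmetries indexed by rational functions $f(x,y)$, and all of these are algebraic.

The first was proved by Iyudu and Shkarin \cite{IS}. We know of no earlier proof of the other two, and in this paper we prove both.

Our main result is Theorem \ref{th:main}, which settles the second prediction for entries of every size. All first integrals come from the determinant of one commutator, and $\Phi^2$ is an explicit translation on the Jacobian of the curve defined by this determinant.

The sizes $3$ and $4$ are special because the star with three leaves is the Dynkin diagram $D_4$, while the star with four leaves is its affine extension. We attach a map of the same kind to any pair of trees and show that it is induced by the Auslander--Reiten translation in one factor and its inverse in the other. This extends the periodicity theorem of \cite{IS} to all simply laced Dynkin diagrams (Theorem \ref{th:trees}).

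The third prediction is stated informally in \cite{Ko}. We prove it with ``algebraic'' understood in the sense of Chomsky and Sch\"utzenberger, and for polynomial $f$ we give a lattice path formula (Theorem \ref{th:alg}).

Several ideas are borrowed. Tensor products of path algebras and their Auslander--Reiten translations underlie Keller's proof of Zamolodchikov periodicity \cite{Ke}. Affine diagrams are realized by equivariant bundles on $\PP^1$ as in \cite{GL,Ki}. The passage from matrices of forms to sheaves on curves is classical \cite{Be}. Theorem \ref{th:alg} combines the factorization method for Lax equations \cite{RS} with Gessel's factorization of lattice paths \cite{Ge}.

Section \ref{sec:results} states the results, and Section \ref{sec:proofs} proves them.

\section{Definitions and main results}\label{sec:results}

We work over $\CC$. For a square matrix $M$ with invertible entries in a ring, define $JM$ by $(JM)_{ji}=M_{ij}^{-1}$. When $JM$ is invertible, put
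\[
\Phi(M)=(JM)^{-1}.
\]
This is the map $I_1\circ I_2\circ I_3$ of \cite{Ko}. Two matrices are \emph{gauge equivalent} if they differ by invertible diagonal factors on the left and on the right. The map $\Phi$ respects this relation.

Let $M$ be a $4\times4$ matrix with entries in $GL_n(\CC)$. Up to gauge equivalence, its first row and column consist of identity matrices, and its other nine entries are determined up to simultaneous conjugation. The \emph{phase space} $\mathcal M_n$ is the variety of irreducible $9$-tuples modulo conjugation. It is irreducible of dimension $8n^2+1$, and $\Phi$ acts on it birationally.

Let $\xi=\operatorname{diag}(\xi_1,\dots,\xi_4)$ and $\eta=\operatorname{diag}(\eta_1,\dots,\eta_4)$ be block diagonal $4n\times4n$ matrices with scalar blocks. For invertible $M$ set
\begin{equation}\label{eq:Delta}
\Delta_M=(\det M)^2\,\det\big(\xi\cdot M\eta M^{-1}-M\eta M^{-1}\cdot\xi\big).
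\end{equation}
Denote the cross-ratio of the $\xi_i$ by
\[
\lambda=\big((\xi_1-\xi_2)(\xi_3-\xi_4):(\xi_1-\xi_3)(\xi_2-\xi_4)\big)\in\PP^1,
\]
and that of the $\eta_j$ by $\mu$. The \emph{boundary} of $\PP^1\times\PP^1$ consists of the six lines on which $\lambda$ or $\mu$ equals $0$, $1$ or $\infty$.

Call a curve of bidegree $(2n,2n)$ \emph{transversal} if it meets each boundary line in $2n$ distinct points and avoids the nine points where these lines cross. A \emph{signing} of such a curve assigns a sign to each of its $12n$ boundary points, with $n$ signs of each kind on every line. Put $g=(2n-1)^2$, the arithmetic genus of the curve.

Let $\mathcal J_n$ be the variety of triples $(\Sigma,\epsilon,\LL)$, where $\Sigma$ is a smooth transversal curve, $\epsilon$ is a signing, and $\LL$ is a line bundle of degree $g-1+n$ on $\Sigma$. The fibers of $(\Sigma,\epsilon,\LL)\mapsto(\Sigma,\epsilon)$ are torsors over the Jacobians $\operatorname{Jac}\Sigma$.

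\begin{theorem}\label{th:main}
For every $n\ge1$ the following hold.

(a) $\Delta_M$ is a form of bidegree $(2n,2n)$ in $(\lambda,\mu)$. For general $M$, the curve $\Sigma_M=\{\Delta_M=0\}$ is smooth and transversal, and $\Sigma_{\Phi(M)}=\Sigma_M$.

(b) There is a birational map $\mathcal M_n\dashrightarrow\mathcal J_n$ of the form $M\mapsto(\Sigma_M,\epsilon_M,\LL_M)$.

(c) Under this map, $\Phi$ replaces $\epsilon$ by $-\epsilon$, and
\[
\Phi^2(\Sigma,\epsilon,\LL)=\big(\Sigma,\epsilon,\LL\otimes\OO_\Sigma(-1,1)\big).
\]

(d) The Zariski closure in $\mathcal J_n$ of a very general orbit of $\Phi$ is the union of the fibers over $(\Sigma,\epsilon)$ and $(\Sigma,-\epsilon)$. Thus it consists of two disjoint copies of an abelian variety of dimension $(2n-1)^2$.
\end{theorem}

The proof occupies Section \ref{sec:main}. By (d), an invariant rational function is constant on very general fibers, so there are essentially no further integrals.

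\begin{corollary}
The field of rational first integrals of $\Phi$ on $\mathcal M_n$ has transcendence degree $4n^2+4n$. It is algebraic over the field generated by the ratios of the coefficients of $\Delta_M$.
\end{corollary}

\begin{example}
Let $n=1$. Split the rows of $M$ into two pairs, and likewise the columns. This cuts $M$ into four $2\times2$ blocks, and there are nine ways to do it. The nine products of four block determinants are, up to sign, the values of $\Delta_M$ at the nine crossing points of the boundary. Their ratios are eight independent integrals. Part (d) gives Kontsevich's two elliptic curves.
\end{example}

\begin{remark}
For scalar entries, Bedford and Truong \cite{BT} showed that the degrees of the iterates of $\Phi$ on $r\times r$ matrices grow at the rate given by the largest root of $z^2-(r^2-4r+2)z+1$. They omit the transposition, which does not affect degrees. Hence the growth is exponential for $r\ge5$.
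\end{remark}

We now place $\Phi$ in a larger family. Let $\Gamma$ and $\Gamma'$ be finite trees, each with at least one edge. Assign parities $|i|\in\mathbb Z/2$ to their vertices so that neighbors $i\sim i'$ have different parities. A \emph{site} is a pair $(i,j)\in\Gamma\times\Gamma'$ with $|i|\ne|j|$, and its \emph{type} is $(|i|,|j|)$. Fix a $\CC$-algebra $\mathcal R$ and a finitely generated free right $\mathcal R$-module $U_{ij}$ for each site.

A \emph{connection} $M$ of a given type is a collection of homomorphisms $U_{ij}\to U_{i'j'}$, one for each site $(i,j)$ of that type and each choice of $i'\sim i$ and $j'\sim j$. The name follows Ocneanu \cite{Oc}. Two connections are gauge equivalent if they differ by automorphisms of the $U_{ij}$.

For $(a,b)\in\Gamma\times\Gamma'$ with $|a|=|b|$, the components of $M$ between the two modules
\[
\bigoplus_{i\sim a}U_{ib}\qquad\text{and}\qquad\bigoplus_{j\sim b}U_{aj}
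\]
form a block $M_{[a,b]}$. For each parity $p$, every component of $M$ lies in exactly one block with $|a|=|b|=p$. If these blocks are invertible, their inverses form a connection $\iota_pM$ of the other type. On connections of type $(1,0)$ put
\[
\Phi=\iota_1\circ\iota_0 .
\]

\begin{example}\label{ex:star}
Let $\Gamma=\Gamma'$ be the star with an odd center $o$ and leaves $1,\dots,r$, and let all $U_{ij}=\mathcal R$. A connection of type $(1,0)$ is a matrix with entries $M_{ij}:U_{oj}\to U_{io}$. Here $\iota_0=J$ and $\iota_1$ is matrix inversion, so $\Phi$ is Kontsevich's map.

More generally, for any tree $\Gamma=\Gamma'$, take $U_{ij}=\mathcal R$ for $i\sim j$ and $U_{ij}=0$ otherwise. Then all blocks are square, and $\Phi$ is defined for generic entries. For paths, the $2\times2$ blocks undergo the square move of dimer models \cite{GK}.
\end{example}

\begin{theorem}\label{th:trees}
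Let $M$ be a connection of type $(1,0)$, and assume that the iterates below are defined.

(a) Suppose that $\Gamma$ and $\Gamma'$ are Dynkin diagrams with the same Coxeter number $h$. Then $\Phi^h(M)$ is gauge equivalent to $M$. If each diagram has type $D_{2l}$, $E_7$ or $E_8$, then already $\Phi^{h/2}(M)$ is gauge equivalent to $M$.

(b) Suppose that $\mathcal R=\CC$ and that $\Gamma,\Gamma'$ are affine diagrams of type $D$ or $E$. Let $G,G'\subset SL_2(\CC)$ be the finite groups with these McKay graphs. There is a $G\times G'$-equivariant complex of sheaves $\FF(M)$ on $\PP^1\times\PP^1$ which determines $M$ up to gauge equivalence and satisfies
\[
\FF(\Phi(M))\cong\FF(M)\otimes\OO(-2,2).
\]
\end{theorem}

See Section \ref{sec:trees} for the proof. For $D_4$ one has $h=6$, and (a) is the theorem of \cite{IS}. Part (b) is a Lax representation for all affine pairs of these types. We establish complete integrability only in the case of Theorem \ref{th:main}.

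Finally, we return to the Catalan series. Let $f\in\CC(x,y)$ be regular at the origin with $f(0,0)=1$, and write $\log f=\sum f_{ab}x^ay^b$. Let $c_{ab}$ be the sum of all words with $a$ letters $X$ and $b$ letters $Y$. Following \cite{Ko}, define a continuous derivation $\delta_f$ of $\CC\langle\langle X,Y\rangle\rangle$ by
\[
\delta_f(X)=[D_f,X],\qquad\delta_f(Y)=0,\qquad\text{where } D_f=\sum f_{ab}c_{ab}.
\]
A series is \emph{algebraic} if, up to a constant, it is a component of the solution without constant terms of a finite system $z_i=p_i(X,Y,z)$. Here the $p_i$ are noncommutative polynomials with no constant term and no monomial consisting of a single $z_j$.

\begin{theorem}\label{th:alg}
One has $\exp(\delta_f)(X)=R_fXR_f^{-1}$ for an algebraic series $R_f$ with constant term $1$. If $f$ is a polynomial and $1-f(X+tY,t^{-1}X+Y)=\sum_jS_jt^j$, then
\[
R_f^{-1}=\sum S_{j_1}S_{j_2}\cdots S_{j_l},
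\]
where the sum runs over all $l\ge0$ and all integer sequences $(j_1,\dots,j_l)$ with total sum $0$ and with all partial sums at most $0$.
\end{theorem}

The proof is in Section \ref{sec:alg}.

\begin{example}
For $f=1-xy$ the steps are $S_{-1}=X^2$, $S_0=XY+YX$ and $S_1=Y^2$. So $XR_f^{-1}Y$ is the sum of all nonempty Dyck words, that is, $\mathbf C=1+XR_f^{-1}Y$.
\end{example}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:trees}}\label{sec:trees}

A \emph{mesh} of type $\Gamma$ in a triangulated category consists of objects $P_i^m$, for $i\in\Gamma$ and integers $m\equiv|i|\pmod2$, and nonzero morphisms $\alpha:P_i^m\to P_{i'}^{m+1}$ for $i\sim i'$. We require that every sequence
\begin{equation}\label{eq:mesh}
P_i^{m-1}\xrightarrow{\ \alpha\ }\bigoplus_{i'\sim i}P_{i'}^m\xrightarrow{\ \alpha\ }P_i^{m+1}
\end{equation}
extend to a distinguished triangle. We use two examples.

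\emph{The Dynkin mesh.} Let $\Lambda$ be the path algebra of a bipartite orientation of a Dynkin diagram $\Gamma$. By \cite{Ha}, the indecomposable objects of $D^b(\Lambda)$ can be labeled $P_i^m$ so that $P_i^{m+2}=\tau^{-1}P_i^m$ and the Auslander--Reiten triangles have the shape \eqref{eq:mesh}. We may arrange that any two prescribed consecutive levels consist of the indecomposable projective modules. Choose irreducible morphisms between these two levels. Completing almost split morphisms to triangles then defines $\alpha$ on all other levels.

We also use that $\tau^{-h}Z\cong Z[2]$ for every object $Z$, and that $\tau^{-h/2}Z\cong Z[1]$ in types $D_{2l}$, $E_7$, $E_8$; see \cite{MY}.

\emph{The McKay mesh.} Let $G\subset SL(E)$, $E=\CC^2$, have McKay graph $\Gamma$ and irreducible representations $\rho_i$. On $\PP(E)$ put $P_i^m=\rho_i\otimes\OO(m)$. Tensor the Euler sequence $0\to\OO(m-1)\to E\otimes\OO(m)\to\OO(m+1)\to0$ with $\rho_i$. This gives an equivariant short exact sequence of the shape \eqref{eq:mesh}.

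For $i\sim i'$, an equivariant map $\rho_i\to\rho_{i'}\otimes\OO(1)$ is unique up to a scalar. Since $\Gamma$ is a tree, these scalars can be chosen, moving outward from a root, so that all the sequences \eqref{eq:mesh} are exact with one set of maps $\alpha$, independent of $m$.

Now take meshes $P$ and $Q$ of the same kind for $\Gamma$ and $\Gamma'$. In the Dynkin case, let the projectives be at levels $-1,0$ for $P$ and at levels $0,1$ for $Q$. The objects $U_{ij}\otimes P_i^m\boxtimes Q_j^{m'}$ lie in the derived category of modules over the tensor product of $\mathcal R$ and the two path algebras in the Dynkin case. In the McKay case they lie in the derived category of equivariant sheaves on $\PP^1\times\PP^1$.

For a connection $M$ of type $(m,m')$ modulo $2$, define the \emph{Lax operator}
\[
L^{m,m'}(M):\ \bigoplus_{i,j}U_{ij}\otimes P_i^m\boxtimes Q_j^{m'}\longrightarrow\bigoplus_{i',j'}U_{i'j'}\otimes P_{i'}^{m+1}\boxtimes Q_{j'}^{m'+1}.
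\]
Its components are those of $M$, tensored with $\alpha\boxtimes\alpha$. Let $\FF^{m,m'}(M)$ be its cone, and abbreviate $L=L^{-1,0}$, $\FF=\FF^{-1,0}$.

\begin{lemma}\label{le:step}
If $p\equiv m'$ and $\iota_pM$ is defined, then $\FF^{m,m'}(M)\cong\FF^{m+1,m'-1}(\iota_pM)$.
\end{lemma}

\begin{proof}
Let $a,b$ range over vertices of parity $p$, and $i,j$ over vertices of the other parity. Use $M_{[a,b]}$ to identify $\bigoplus_{i\sim a}U_{ib}$ with $\bigoplus_{j\sim b}U_{aj}$, and call this module $T_{ab}$. Put
\[
\mathcal T=\bigoplus_{a,b}T_{ab}\otimes P_a^{m+1}\boxtimes Q_b^{m'}.
\]
The inclusions of summands into $T_{ab}$, tensored with $\alpha\boxtimes1$ and $1\boxtimes\alpha$, give morphisms
\[
u:\bigoplus_{i,b}U_{ib}\otimes P_i^m\boxtimes Q_b^{m'}\to\mathcal T,\qquad
v:\bigoplus_{a,j}U_{aj}\otimes P_a^{m+1}\boxtimes Q_j^{m'-1}\to\mathcal T.
\]
Write $T_{ab}=\bigoplus_{j\sim b}U_{aj}$. By \eqref{eq:mesh} for $Q$, the cone of $v$ is $\bigoplus U_{aj}\otimes P_a^{m+1}\boxtimes Q_j^{m'+1}$. The composite of $u$ with the map to this cone is $L^{m,m'}(M)$.

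Now write $T_{ab}=\bigoplus_{i\sim a}U_{ib}$. By \eqref{eq:mesh} for $P$, the cone of $u$ is $\bigoplus U_{ib}\otimes P_i^{m+2}\boxtimes Q_b^{m'}$. The composite of $v$ with the map to this cone is $L^{m+1,m'-1}(\iota_pM)$.

By the octahedral axiom, the cones of both Lax operators are isomorphic to the cone of $(u,v)$.
\end{proof}

Applying the lemma $2l$ times, we get
\begin{equation}\label{eq:iterate}
\FF(M)\cong\FF^{2l-1,-2l}(\Phi^l(M)).
\end{equation}

\begin{lemma}\label{le:faithful}
Every morphism $\FF(M)\to\FF(M')$ lifts to a unique family of endomorphisms of the $U_{ij}$ intertwining $M$ with $M'$. In particular, $\FF(M)\cong\FF(M')$ implies that $M$ and $M'$ are gauge equivalent.
\end{lemma}

\begin{proof}
Let $\mathcal S_0$ and $\mathcal S_1$ be the source and target of $L$. In both meshes, $\Hom^\bullet(P_i^l,P_{i'}^l)=\delta_{ii'}\CC$ for $l=-1,0$, and $\Hom^\bullet(P_{i'}^0,P_i^{-1})=0$. The same holds for $Q$ at levels $0,1$.

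By the K\"unneth formula, $\Hom^\bullet(\mathcal S_1,\mathcal S_0)=0$. Hence a morphism of cones extends uniquely to a morphism of the triangles $\mathcal S_0\to\mathcal S_1\to\FF$, and isomorphisms extend to isomorphisms. The K\"unneth formula also shows that endomorphisms of $\mathcal S_0$ and $\mathcal S_1$ are families of endomorphisms of the $U_{ij}$. Since $\alpha\boxtimes\alpha\ne0$, such a family intertwines $L(M)$ with $L(M')$ exactly when it intertwines $M$ with $M'$.
\end{proof}

In the Dynkin case we have $P_i^{m+2h}\cong P_i^m[2]$. The spaces $\Hom(P_i^{-1},P_{i'}^0)$, $i\sim i'$, are one-dimensional and $\Gamma$ is a tree. So these isomorphisms can be chosen to commute with $\alpha$ between the levels $m=-1$ and $m=0$. Likewise $Q_j^{m-2h}\cong Q_j^m[-2]$ compatibly with $\alpha$ for $m=0,1$.

The two shifts cancel in the external product. Hence $L^{2h-1,-2h}(N)\cong L(N)$ for every connection $N$. Now \eqref{eq:iterate} and Lemma \ref{le:faithful} give the first assertion of (a). The second follows in the same way with $h/2$ and the shifts $[\pm1]$.

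In the McKay case $L^{1,-2}(N)=L(N)\otimes\OO(2,-2)$. So (b) follows from \eqref{eq:iterate} with $l=1$ and Lemma \ref{le:faithful}. \hfill$\square$

\subsection{Proof of Theorem \ref{th:main}}\label{sec:main}

We apply Theorem \ref{th:trees}(b) to the star with four leaves, with all $U_{ij}=\CC^n$.

Let $[\,\cdot\,,\cdot\,]$ be the determinant form on $E=\CC^2$. Let $\sigma_1=1,\sigma_2,\sigma_3,\sigma_4\in SL(E)$ be the quaternion units, and let $G=\{\pm\sigma_i\}$. Define characters $\chi_i$ of $G$ by $\gamma\sigma_i\gamma^{-1}=\chi_i(\gamma)\sigma_i$. The McKay graph of $G$ has center $E$ and leaves $\chi_1,\dots,\chi_4$.

Let $s,s'\in E$ be homogeneous coordinates on the two copies of $\PP(E)$, and put $d_i=\sigma_is$, $c_j=\sigma_js'$. The $d_i$ span $E$ for all $s\ne0$. Moreover $\sum_i[w,d_i]d_i=0$ for all $w\in E$, because $\sum_i\sigma_iN\sigma_i^{-1}=0$ for the traceless operator $N=[\,\cdot\,,s]s$. We may therefore take the maps $\alpha$ to be $w\mapsto[w,d_i]$ and $1\mapsto d_i$. The Lax operator becomes the $8n\times8n$ matrix
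\begin{equation}\label{eq:Lax}
\begin{gathered}
L(M):\ \bigoplus_j\CC^n\otimes\big(E(-1)\boxtimes\chi_j\big)\longrightarrow\bigoplus_i\CC^n\otimes\big(\chi_i\boxtimes E(1)\big),\\
L(M)_{ij}=M_{ij}\otimes[\,\cdot\,,d_i]\,c_j .
\end{gathered}
\end{equation}
The center of $G\times G$ acts trivially on both terms, so they are equivariant for $\overline G=(G/\pm1)^2$.

The cross-ratio of the $d_i$ is
\[
\big([d_1,d_2][d_3,d_4]:[d_1,d_3][d_2,d_4]\big)=\big(-[s,\sigma_2s]^2:[s,\sigma_3s]^2\big).
\]
These two quartics are $G$-invariant and have no common zero. So they define the quotient map $\PP(E)\to\PP^1$ by $G/\pm1$. It is ramified at the eigenlines of $\sigma_2,\sigma_3,\sigma_4$, which lie over $0,\infty,1$. Let $\pi:\PP(E)^2\to\PP^1\times\PP^1$ be the product of two copies of this map. Then $\pi^*\OO(a,b)=\OO(4a,4b)$ equivariantly.

\begin{lemma}\label{le:det}
$\Delta_M$ is a form of bidegree $(2n,2n)$ in $(\lambda,\mu)$, and $\det L(M)=\pm\pi^*\Delta_M$.
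\end{lemma}

\begin{proof}
Consider the matrix in \eqref{eq:Lax} for arbitrary vectors $d_i,c_j\in E$. Its determinant is invariant under $SL(E)\times SL(E)$ and has degree $2n$ in each of the eight vectors. By classical invariant theory, it is a form of degree $2n$ in $[d_1,d_2][d_3,d_4]$ and $[d_1,d_3][d_2,d_4]$, and of degree $2n$ in the same two expressions in the $c_j$.

For $d_i=(1,\xi_i)$ and $c_j=(1,\eta_j)$, the matrix is, after reordering,
\[
\begin{pmatrix}\xi M&-M\\ \xi M\eta&-M\eta\end{pmatrix}
=\begin{pmatrix}\xi&-1\\ \xi N&-N\end{pmatrix}\begin{pmatrix}M&0\\0&M\end{pmatrix},\qquad N=M\eta M^{-1}.
\]
Subtracting $N$ times the first block row from the second gives \eqref{eq:Delta}.
\end{proof}

When $\Delta_M\ne0$, the complex $\FF(M)$ is the sheaf $\operatorname{coker}L(M)$, and its divisor is $\pi^*\Sigma_M$. Theorem \ref{th:trees}(b) therefore gives $\Sigma_{\Phi(M)}=\Sigma_M$.

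\begin{lemma}\label{le:boundary}
For general $M$ the curve $\Sigma_M$ is transversal. Over a boundary point of $\Sigma_M$, the stabilizer in $\overline G$ has order $2$ and acts on the fiber of $\FF(M)$ by a sign. These signs form a signing $\epsilon_M$.
\end{lemma}

\begin{proof}
Let $s$ be an eigenvector of $\sigma_2$. Then $d_1,d_2$ lie on one eigenline of $\sigma_2$, and $d_3,d_4$ lie on the other. So $L(M)$ splits into two blocks of size $4n$, with rows $i\in\{1,2\}$ and $i\in\{3,4\}$. On their targets $\sigma_2$ acts by $\chi_i(\sigma_2)=+1$ and $-1$, respectively. The determinant of each block is $SL(E)$-invariant of degree $n$ in each $c_j$, so it is a form of degree $n$ in $\mu$.

Suppose $n=1$ and $M$ is general. The columns of the first block are, up to scaling its rows, the vectors $(M_{1j},M_{2j})\otimes c_j$. They are dependent exactly when $\mu$ is the cross-ratio of the four points $(M_{1j}:M_{2j})$. The same holds for the second block with rows $3,4$.

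Thus, for a direct sum of $n$ general scalar matrices, the $2n$ roots of the two determinants are distinct and differ from $0,1,\infty$. This is an open condition, so it holds for general $M$. The roots of the first determinant have sign $+$, and those of the second have sign $-$.

The other five lines are treated in the same way. When $s'$ is an eigenvector, the splitting is by pairs of columns.
\end{proof}

Let $\mathcal U\subset\mathcal M_n$ be the dense open set on which $\Sigma=\Sigma_M$ is transversal. Such a curve is connected. It is reduced, because every component meets the boundary. Its preimage $\widetilde\Sigma$ under $\pi$ is reduced, and is smooth at the points over the boundary.

The sheaf $\FF(M)$ is the cokernel of a square matrix with reduced determinant. Hence it is a torsion-free sheaf of rank one on $\widetilde\Sigma$, and it is invertible at smooth points. Put
\[
\LL_M=\big(\pi_*\FF(M)\big)^{\overline G}.
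\]
This is a torsion-free sheaf of rank one on $\Sigma$. The source of \eqref{eq:Lax} has no cohomology, and the invariant cohomology of the target is $\CC^n$ in degree $0$. So $\chi(\LL_M)=n$, that is, $\deg\LL_M=g-1+n$.

Away from the boundary, $\pi$ is an unramified Galois covering. Over a boundary point, $\widetilde\Sigma$ has a local coordinate $z$ on which the stabilizer acts by $z\mapsto-z$. Therefore the natural map $\pi^*\LL_M\to\FF(M)$ is an isomorphism, except for simple zeros over the points with sign $-$. Equivariantly,
\begin{equation}\label{eq:recover}
\FF(M)\cong\pi^*\LL_M\otimes\OO_{\widetilde\Sigma}(B^-),
\end{equation}
where $B^-$ is the reduced preimage of those points.

By \eqref{eq:recover} and Lemma \ref{le:faithful}, the triple $(\Sigma_M,\epsilon_M,\LL_M)$ determines the point $M\in\mathcal U$. They also show that $\LL_M$ is simple, since the $9$-tuple defining $M$ is irreducible. The sheaves $\LL_M$ vary in flat families, because $L(M)$ is injective for every $M\in\mathcal U$.

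We use the following result \cite[Theorem 2.3]{MRV}. For a connected reduced projective curve with planar singularities, line bundles are dense in the moduli scheme of simple torsion-free sheaves of rank one. In particular, the dimension of this scheme is the arithmetic genus of the curve.

A curve has finitely many signings. So every fiber of the map $M\mapsto\Sigma_M$ on $\mathcal U$ has dimension at most $g$. Its image therefore has dimension at least
\[
8n^2+1-(2n-1)^2=4n^2+4n=\dim|\OO(2n,2n)| .
\]
Hence the map is dominant, and $\Sigma_M$ is smooth for general $M$. This completes (a).

\begin{lemma}
The variety $\mathcal J_n$ is irreducible of dimension $8n^2+1$.
\end{lemma}

\begin{proof}
The dimension is $4n^2+4n+g$. For irreducibility, it suffices to show that the monodromy on the $12n$ boundary points is the full product $(S_{2n})^6$.

Restriction of forms to a boundary line is surjective, so the monodromy maps onto each factor. The forms whose restriction to that line has a multiple root make up an irreducible hypersurface. These six hypersurfaces are distinct: take $2n$ curves of bidegree $(1,1)$, two of which cross on a chosen line and which are otherwise general. A small loop around one of the hypersurfaces thus gives a transposition in the corresponding factor and the identity in the others. The conjugates of these six elements generate the product.
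\end{proof}

On a d dense open subset of $\mathcal M_n$ we have obtained an injective morphism to $\mathcal J_n$. Both varieties are irreducible of the same dimension, so the morphism is birational. This gives (b).

For (c), recall that $\FF(\Phi(M))\cong\FF(M)\otimes\OO(-2,2)$. The eigenvalues of $\sigma_2,\sigma_3,\sigma_4$ are $\pm\sqrt{-1}$. So each of them acts by $-1$ on the fibers of $\OO(\pm2)$ at its fixed points, and $\Phi$ reverses all signs. Since $\OO(-4,4)=\pi^*\OO(-1,1)$, the projection formula gives the formula for $\Phi^2$.

Part (d) follows from (c) and the next lemma. Here we use that all iterates of a very general point are defined and lie in the open set where the map of (b) is an isomorphism.

\begin{lemma}
For a very general curve $\Sigma$ of bidegree $(2n,2n)$, the class $\theta$ of $\OO_\Sigma(-1,1)$ generates a Zariski dense subgroup of $\operatorname{Jac}\Sigma$.
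\end{lemma}

\begin{proof}
Every curve with algebraically independent coefficients is obtained by extension of scalars from the generic curve over $\mathbb Q$, and density is insensitive to extension of scalars. So it suffices to treat the generic curve, over the function field $K$ of the complex linear system.

The identity component of the closure of $\mathbb Z\theta$ is an abelian subvariety defined over $K$. It gives a monodromy-invariant subspace of $H_1(\Sigma,\mathbb Q)$. The linear system is very ample and $H^1(\PP^1\times\PP^1)=0$. By Lefschetz theory, the monodromy representation is therefore irreducible \cite[Theorem 3.27]{Vo}. It remains to show that $\theta$ has infinite order.

Suppose $m\theta=0$ with $m>0$. By semicontinuity, $\OO(-m,m)$ has a nonzero section on every curve of the system. Take the union of $2n$ distinct graphs $\mu=t_l\lambda$, with $t_l\ne0$. They all pass through $(0,0)$ and $(\infty,\infty)$.

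The bundle has degree $0$ on each graph. In the standard frame at $(0,0)$, the section is therefore a constant on each graph. These constants agree at $(0,0)$, so they are equal and nonzero. Agreement at $(\infty,\infty)$ then forces all the numbers $t_l^m$ to be equal. This fails for general $t_l$.
\end{proof}

All parts of Theorem \ref{th:main} are now established. \hfill$\square$

\subsection{Proof of Theorem \ref{th:alg}}\label{sec:alg}

We work with series in $X,Y$ whose coefficients lie in $\CC[s,t^{\pm1}]$. By induction on word length, every such series with constant term $1$ factors uniquely as $B_-B_+$, where both factors have constant term $1$, the series $B_--1$ involves only negative powers of $t$, and $B_+$ involves only nonnegative powers of $t$.

Put $Z=X+tY$ and
\[
H=\log f(Z,t^{-1}Z)=\sum f_{ab}\,t^{-b}Z^{a+b}.
\]
The coefficient of $t^0$ in $H$ is $D_f$. Factor $e^{sH}=B_-B_+$, and let $R(s)=B_+|_{t=0}$. Since $Z$ commutes with $e^{sH}$, we have
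\[
Z(s):=B_+ZB_+^{-1}=B_-^{-1}ZB_- .
\]
The first expression has no negative powers of $t$. The second has no powers above $t^1$, and its coefficient of $t^1$ is $Y$. Hence $Z(s)=X(s)+tY$ with $X(s)=R(s)XR(s)^{-1}$.

Differentiating the factorization in $s$ gives
\[
B_-^{-1}HB_-=B_-^{-1}\dot B_-+\dot B_+B_+^{-1}.
\]
The left side is $H$ evaluated at $Z(s)$. Comparing coefficients of $t^0$, we get $\dot RR^{-1}=D_f(X(s),Y)$, and so
\[
\dot X(s)=[D_f(X(s),Y),X(s)],\qquad X(0)=X.
\]
The series $\exp(s\delta_f)(X)$ solves the same problem, whose solution is unique by induction on word length. So we may take $R_f=R(1)$. From now on, $s=1$ and $F=f(Z,t^{-1}Z)=B_-B_+$.

Suppose that $f$ is a polynomial, so that $F=1-\sum_{j=-p}^qS_jt^j$ with polynomials $S_j$ without constant term. The identities $B_-=FB_+^{-1}$ and $B_+=B_-^{-1}F$ show that
\[
B_-=1+\sum_{j=-p}^{-1}z_jt^j,\qquad B_+=1+\sum_{j=0}^qz_jt^j .
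\]
Comparing coefficients in $F=B_-B_+$ gives the finite system
\[
z_j=-S_j-\sum_{i<0\le l,\ i+l=j}z_iz_l\qquad(-p\le j\le q).
\]
Thus $R_f=1+z_0$ is algebraic.

If instead $1/f$ is a polynomial, apply the same argument to $F^{-1}=B_+^{-1}B_-^{-1}$. It shows that $R_f^{-1}$ is algebraic.

In general, write $f=f_1f_2$, where $f_1$ and $1/f_2$ are polynomials with value $1$ at the origin. Factor $f_1(Z,t^{-1}Z)=B_-B_+$ and put $Z'=B_+ZB_+^{-1}$. Then factor $f_2(Z',t^{-1}Z')=B'_-B'_+$. We obtain $F=(B_-B'_-)(B'_+B_+)$, and hence
\[
R_f=R_{f_2}\big(R_{f_1}XR_{f_1}^{-1},Y\big)\,R_{f_1}.
\]
Algebraic series are closed under products, under inversion of series with constant term $1$, and under substitution of algebraic series without constant term \cite[Chapter IV]{SS}. Therefore $R_f$ is algebraic.

It remains to prove the path formula for polynomial $f$. The series $F^{-1}$ is the sum over all paths $(j_1,\dots,j_l)$ of the terms $S_{j_1}\cdots S_{j_l}t^{j_1+\dots+j_l}$. Cut each path at the last moment when it attains its maximal height. This gives $F^{-1}=N_+N_-$, where $N_+$ counts the paths that end at their maximal height, and $N_-$ counts the paths that stay strictly below their starting point once they have left it. By uniqueness of the factorization, $N_\pm=B_\pm^{-1}$. So $R_f^{-1}$ is the coefficient of $t^0$ in $N_+$, which is the stated sum. \hfill$\square$

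\end{document}
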